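\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\cB}{{\mathscr B}}
\newcommand{\cM}{{\mathscr M}}
\newcommand{\cN}{{\mathscr N}}
\newcommand{\cO}{{\mathscr O}}
\newcommand{\se}{{\mathsf e}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ort}{O}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
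\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[A locally complete family of type OG6]{Equations for a locally complete family of hyperk\"ahler sixfolds of type OG6}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe by explicit equations the general polarized hyperk\"ahler sixfold of type OG6 whose polarization has square $4$ and divisibility $2$. It is the normalization of a distinguished irreducible component of an intersection of $135$ quadrics in $\PP^{39}$. Each quadric has four terms, the system of equations is symmetric under the Weyl group of $E_6$, and the coefficients are given by closed formulae in terms of eight points on a line. The equations are derived from the action of the automorphisms which are trivial on second cohomology.
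\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and motivation}
Few locally complete families of polarized hyperk\"ahler (HK) varieties of dimension greater than $2$ have been described explicitly. The classical examples, such as those in \cite{BD,OG2,DV}, are of type $K3^{[n]}$. O'Grady \cite{OG3} proposed to look for families of Kummer type and of type OG6 by means of the automorphisms acting trivially on $H^2$, which should play the part that translations play for abelian varieties. For fourfolds of Kummer type this idea was developed in \cite{ABGR}. Giovenzana, Rojas and Song \cite{GRS} have recently obtained a locally complete family of such fourfolds, whose general member is an irreducible component of an intersection of Heisenberg invariant cubics in $\PP^8$.

Polarized manifolds of type OG6 have $5$ moduli. O'Grady's construction \cite{OG1} by sheaves on abelian surfaces accounts for $3$ of them. The deformations on which the exceptional divisor survives, which are related to manifolds of type $K3^{[3]}$, account for $4$, see \cite{MRS,FF}. Several of the moduli spaces are proved to be uniruled in \cite{BBFW}, where the absence of any explicit construction is pointed out. To our knowledge, the literature contains no equations for a locally complete family of either of O'Grady's two deformation types. The purpose of this paper is to give such equations for type OG6.

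\subsection{Main results}
Let $\cM$ be the moduli space of polarized HK manifolds $(X,L)$ of type OG6 such that $L$ has Beauville--Bogomolov--Fujiki square $4$ and divisibility $2$. It is irreducible of dimension $5$.

The equations are indexed by a finite geometry. Let $V:=\FF_3^5$, with the bilinear form $(z,z')=\sum z_iz'_i$. We denote a point of $\PP(V)$ by either of the two vectors representing it. There are $40$ points with $(z,z)=0$, and we let $\Omega$ be their set. The $36$ points with $(z,z)=-1$ are the \emph{roots}, and the $45$ points with $(z,z)=1$ are the \emph{axes}. A \emph{frame} is a set of four mutually orthogonal roots. There are $135$ frames, and each is orthogonal to exactly one axis. The group $W:=\Ort(V)/\pm1$ is the Weyl group of $E_6$; roots, frames and points of $\Omega$ correspond to the subsystems of $E_6$ of types $A_1$, $4A_1$ and $3A_2$.

Let $\PP^{39}$ have coordinates $x_a$, $a\in\Omega$, and let $\beta=(\beta_r)\in(\CC^*)^{36}$ be indexed by the roots. We let $Z_\beta\subset\PP^{39}$ be the scheme defined by the $135$ equations
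\begin{equation}\label{quadrics}
\sum_{r\in F}\beta_r\,x_{e+r}\,x_{e-r}=0,\qquad\text{$F$ a frame, $e$ its axis.}
\end{equation}
The nine roots orthogonal to a point $a\in\Omega$ fall into three triples $\{r,r+a,r-a\}$. We let $\cB\subset(\CC^*)^{36}$ be the variety defined by the $40$ equations
\begin{equation}\label{cubics}
\sum\beta_r\,\beta_{r+a}\,\beta_{r-a}=0,\qquad a\in\Omega,
\end{equation}
where the sum is over these three triples.

\begin{thm}\label{thm:main}
The variety $\cB$ is irreducible, and for general $\beta\in\cB$ the following hold.
\begin{enumerate}
\item For each axis $e$, there are exactly $128$ points of $Z_\beta$ whose non zero coordinates are precisely the $x_a$ with $a\perp e$. These are smooth points of $Z_\beta$, and all of them, for all $e$, lie on the same irreducible component $Y_\beta$.
\item $Y_\beta$ has dimension $6$ and degree $3840$, and it is smooth in codimension $1$.
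\item The normalization $X_\beta$ of $Y_\beta$ is a HK manifold of type OG6. The pull-back $L_\beta$ of $\cO(1)$ has square $4$ and divisibility $2$, and the $x_a$ form a basis of $H^0(X_\beta,L_\beta)$.
\end{enumerate}
Moreover the general point of $\cM$ is represented by some $(X_\beta,L_\beta)$, i.e.~the family is locally complete.
\end{thm}

The equations \eqref{cubics} can be solved. Fix a frame $\{r_1,\dots,r_4\}$ with axis $e$. The roots are the $r_i$, the eight points $\pm r_1\pm r_2\pm r_3\pm r_4$, and the $24$ points $e\pm r_i\pm r_j$. Given eight vectors $v=(v_1^\pm,\dots,v_4^\pm)$ in $\CC^2$, define $\beta(v)$ by
\begin{equation}\label{param}
\begin{aligned}
\beta_{\pm r_1\pm r_2\pm r_3\pm r_4}&=1,\\
\beta_{e+\epsilon r_i+\eta r_j}&=\det(v_i^{\epsilon},v_j^{\eta})\quad\text{for } ij\in\{12,23,31,14,24,34\},\\
\beta_{r_l}&=-\beta_{e+r_i-r_j}\beta_{e+r_j-r_k}\beta_{e+r_k-r_i}\\
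&\qquad-\beta_{e-r_i+r_j}\beta_{e-r_j+r_k}\beta_{e-r_k+r_i},
\end{aligned}
\end{equation}
where $\epsilon,\eta$ are signs and, in the last formula, $\{i,j,k,l\}=\{1,2,3,4\}$.

\begin{thm}\label{thm:eight}
For general $v$, the point $\beta(v)$ belongs to $\cB$ and satisfies Items (1)--(3) of Theorem~\ref{thm:main}. The polarized manifold $X_{\beta(v)}$ depends only on the projective equivalence class of the eight ordered points $[v_i^\pm]\in\PP^1$, and the resulting map $M_{0,8}\dashrightarrow\cM$ is dominant and generically finite.
\end{thm}

In particular $L$ is base point free for general $(X,L)\in\cM$, and the map that it defines is an embedding away from a subset of codimension at least $2$. We do not prove that $Y_\beta$ is normal, i.e.~that $L$ is very ample.

\subsection{Outline of the paper}
Let $T\cong(\ZZ/2)^8$ be the group of automorphisms of $X$ acting trivially on $H^2(X)$. In Section~\ref{sec:fixed} we show that $135$ elements of $T$ fix $16$ $K3$ surfaces each, and that the other $120$ involutions have isolated fixed points.

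In Section~\ref{sec:sections} we study the action of the theta group of $L$, which is commutative, on $H^0(X,L)$. There are $40$ eigenlines, and they are naturally indexed by $\Omega$. A dimension count gives one quadratic relation for each frame, with unknown coefficients.

In Section~\ref{sec:K3} we restrict these relations to a fixed $K3$ surface and to its normal bundle. It turns out that they define the image of $X$ near all but finitely many points of the surface. Since every effective divisor on a very general $X$ is ample, this local statement is enough to identify $X$ with the normalization of a component.

In Section~\ref{sec:coeff} we determine the coefficients and prove the two theorems.

The use of theta groups is O'Grady's idea \cite{OG3}. Fixed $K3$ surfaces in manifolds of type OG6 were found by Mongardi and Wandel \cite{MW}. Fixed loci of automorphisms acting trivially on $H^2$ were used to study general manifolds of Kummer type in \cite{HT2,Flo}.

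\section{Translations of HK manifolds of type OG6}\label{sec:fixed}

\subsection{Preliminaries}\label{subsec:prel}
Let $X$ be a HK manifold of type OG6, and let $q$ be its Beauville--Bogomolov--Fujiki form. We use the following known results.
\begin{enumerate}
\item[(a)] $H^2(X;\ZZ)\cong U^3\oplus\ZZ g_1\oplus\ZZ g_2$ with $q(g_i)=-2$, and $\int_Xx^6=60\,q(x)^3$, see \cite{Rap}. For a line bundle $M$ one has $\chi(M)=4\binom{q(M)/2+3}{3}$, see \cite{Rio}.
\item[(b)] The odd cohomology vanishes and $\sum_jh^{1,j}(X)=24$, see \cite{MRS}. Under the Looijenga--Lunts--Verbitsky (LLV) algebra $\mathfrak{so}(4,6)$, the space $H^*(X;\RR)$ is the sum of two irreducible modules of dimensions $210$ and $120$, of $135$ copies of the standard module, and of $240$ copies of the trivial one, see \cite[Theorem~1.1]{GKLR}.
\item[(c)] The group $T$ of \emph{translations}, i.e.~of automorphisms acting trivially on $H^2(X)$, is isomorphic to $(\ZZ/2)^8$, see \cite{MW}. Its action extends to all deformations of $X$, see \cite[Theorem~2.1]{HT2}. For a line bundle $M$ let $\se^M\colon T\times T\to\{\pm1\}$ be the commutator pairing of its theta group. If $M$ is primitive of divisibility $1$ then $\se^M$ is non trivial, see \cite[Theorem~4.1(1),(2)]{OG3}.
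\item[(d)] The monodromy group on $H^2$ is $\Ort^+(H^2(X;\ZZ))$. The K\"ahler cone is a chamber cut out in the positive cone by the integral $(1,1)$ classes of square $-2$, and by those of square $-4$ and divisibility $2$. A primitive nef line bundle of square $0$ is the pull-back of $\cO(1)$ under a Lagrangian fibration onto $\PP^3$. See \cite{MR}, and for the last statement also \cite[Theorem~1.2]{Mat}.
\end{enumerate}
We write $T$ additively. Let $u_i,u_i'$ be the standard basis of the $i$-th copy of $U$. In a class of square $4$ and divisibility $2$ the coefficients of $g_1$ and $g_2$ are odd. By Eichler's criterion these classes form a single $\Ort^+$-orbit, that of
\begin{equation}\label{acca}
h:=2u_1+2u_1'+g_1+g_2,\qquad h^\perp\cong U^2\oplus A_3(-1).
\end{equation}
By (d) and the global Torelli theorem, $\cM$ is irreducible of dimension $5$, and the monodromy group of polarized families is the stabilizer of $h$ in $\Ort^+$, see \cite[Sections~7,~8]{Mar}.

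\subsection{Fixed loci}

\begin{prp}\label{prp:fixed}
There is a non degenerate quadratic form $\kappa\colon T\to\FF_2$, vanishing on exactly $135$ non zero elements, such that the following hold for $0\neq t\in T$.
\begin{enumerate}
\item If $\kappa(t)=0$, then $\Fix(t)$ consists of $16$ disjoint $K3$ surfaces, permuted transitively by $T$. If $S$ is one of them and $\cN$ is its normal bundle, then $c_2(\cN)=8$, and $\int_Sx^2=2q(x)$ for $x\in H^2(X)$.
\item If $\kappa(t)=1$, then $\Fix(t)$ consists of $256$ points. If $L$ has square $4$ and divisibility $2$, an involution of $L$ lifting $t$ acts as $+1$ over half of these points, and as $-1$ over the other half.
\end{enumerate}
\end{prp}

\begin{proof}
All the statements are invariant under deformation (for the last one, view $L$ as an equivariant topological line bundle). Hence we may assume that $X$ is the resolution, constructed in \cite{OG1}, of the Albanese fiber $K$ of the moduli space of sheaves with Mukai vector $(2,0,-2)$ on a Jacobian surface $J$. The singular locus of $K$ is $(J\times\wh J)/\pm1$. Along its smooth part $K$ has transverse singularities of type $A_1$, and $T=(J\times\wh J)[2]$ acts on it by translations. The exceptional divisor $\Sigma\subset X$ has class $2\alpha$, and we may take $g_2=\alpha$.

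The element $t$ has $128$ fixed points on $(J\times\wh J)/\pm1$. They are smooth points, permuted simply transitively by $T/\la t\ra$. Let $R_1,\dots,R_{128}\subset\Sigma$ be the smooth rational curves lying over them. The lifts of the elements of $T$ to the double cover of $X$ branched over $\Sigma$ form a central extension of $T$ by $\ZZ/2$. Squaring in this extension defines a quadratic form $\kappa$. The symplectic form pairs the tangent line of $R_i$ with the normal line of $\Sigma$, so at a fixed point $t$ acts on these lines by the same sign. Thus $\kappa(t)=0$ if and only if $t$ fixes the $R_i$ pointwise.

Let $S$ be a component of $\Fix(t)$ of positive dimension. It is symplectic and it deforms with $X$. The Hodge structure on $H^2(\,\cdot\,;\QQ)$ of a very general deformation is irreducible, and hence $H^2(X;\QQ)\to H^2(S;\QQ)$ is injective. In particular $S$ meets $\Sigma$. Since $S\cap\Sigma\subset\bigcup R_i$, we get that $S$ is a surface containing some $R_i$. Therefore $S$ is a $K3$ surface and $\kappa(t)=0$.

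In the holomorphic Lefschetz formula for $\cO_X$ and for $\Omega^1_X$, an isolated fixed point contributes $1/64$ and $-6/64$ respectively. A $K3$ surface with $c_2(\cN)=\nu$ contributes $(8+\nu)/64$ and $(\nu-56)/32$. The Lefschetz number of $\cO_X$ is $4$.

If $\kappa(t)=1$, each $R_i$ contains two isolated fixed points, and by the Lefschetz formula there are no others. The degree of $L$ on $R_i$ is $q(L,\alpha)/2$, which is odd. Hence the signs over the two points are opposite. This proves (2).

Let $\kappa(t)=0$, and suppose that $\Fix(t)$ consists of $m$ surfaces and $n$ points. The surfaces are permuted transitively by $T$. The stabilizer in $T/\la t\ra$ of one of them, say $S$, has order $g=128/m$. It acts symplectically on $S$, and faithfully because it permutes simply transitively the $R_i\subset S$. A symplectic involution has trace $6$ on $H^2(S)$, so the invariant part of $H^2(S)$ has dimension $6+16/g$. This is at least $b_2(X)=8$, and hence $m\ge16$. On the other hand $m(8+\nu)+n=256$, so the Lefschetz number of $\Omega^1_X$ equals $8-2m-n/8$. By (b) it is at least $-24$. It follows that $m=16$, $n=0$, $\nu=8$. The quadratic form $\int_Sx^2$ vanishes on the periods of all small deformations of $X$, so it is a multiple of $q$. The divisor $\Sigma_{|S}$ is the sum of $8$ disjoint $(-2)$-curves and $q(\Sigma)=-8$, so the factor is $2$. This proves (1).

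It remains to determine the type of $\kappa$. By the topological Lefschetz formula, the character of $H^*(X)$ is $1536\cdot\one_{\{0\}}+320+64(-1)^\kappa$. For a character $\psi$ of $T$ let $G(\psi):=\sum_t(-1)^{\kappa(t)}\psi(t)$. The multiplicity of $\psi$ in $H^*(X)$ is $6+G(\psi)/4$ if $\psi\ne1$, and $326+G(1)/4$ if $\psi=1$. The eigenspaces are LLV submodules, and those of dimension less than $10$ are trivial modules. If the polar form of $\kappa$ were degenerate, $G$ would vanish on at least $191$ non trivial characters, and there would be more than $240$ trivial summands, against (b). Hence $\kappa$ is non degenerate and $G$ takes the values $\pm16$. Non trivial characters then have multiplicity at most $10$, so the invariant part has dimension at least $210+120$. This forces $G(1)=16$, i.e.~$\kappa$ has $136$ zeroes.
\end{proof}

Let $M$ be a line bundle and let $t$ act on it as an involution. By the above, the contributions of a fixed $K3$ surface and of an isolated fixed point to the Lefschetz number of $M$ are
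\begin{equation}\label{lefschetz}
\pm\frac{q(M)+4}{16}\qquad\text{and}\qquad\pm\frac1{64},
\end{equation}
where the sign is the one by which $t$ acts on the fibers of $M$.

We let $\la\,,\ra$ be the polar form of $\kappa$, and we use it to identify $T$ with its group of characters. For a function $f$ on $T$ let $\wh f(s):=2^{-8}\sum_t(-1)^{\la s,t\ra}f(t)$. The transform of $(-1)^\kappa$ is $(-1)^\kappa/16$.

\begin{rmk}
Proposition~\ref{prp:fixed} disagrees with two statements in the literature, neither of which is used here. The $16$ surfaces were found in \cite{MW} for $30$ of the involutions. For the remaining ones, the preprint version of \cite{MW} lists either $2$ surfaces or $16$ points; note that $16$ points would give Lefschetz number $1/4$ instead of $4$. Secondly, $(-1)^{\la\,,\ra}$ is the commutator pairing of the line bundle with class $\alpha$. This pairing is therefore non degenerate, whereas \cite[Theorem~4.1(3)]{OG3} asserts that it is trivial. The discrepancy concerns only classes of divisibility $2$ and square congruent to $-2$ modulo $8$.
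\end{rmk}

\section{Sections of the polarization}\label{sec:sections}

\subsection{Preliminaries on frames}\label{subsec:frames}
The set $\Omega$, together with the isotropic lines of $\PP(V)$, is the generalized quadrangle $Q(4,3)$. Its automorphism group is $W$, of order $51840$. By Witt's theorem $W$ is transitive on ordered frames. Each of the $540$ pairs of non orthogonal points of $\Omega$ equals $\{e+r,e-r\}$ for a unique frame $F$, with axis $e$, and a unique $r\in F$. We call $x_{e+r}x_{e-r}$ the \emph{monomial of $r$ in $F$}.

A frame $F=\{r_1,\dots,r_4\}$ with axis $e$ determines a partition of $\Omega$ into the sets
\[
A_F=\{\pm r_i\pm r_j\pm r_k\},\quad B_F=\{e\pm r_i\},\quad C_F=\{e\pm r_1\pm r_2\pm r_3\pm r_4\},
\]
of cardinalities $16$, $8$, $16$. They are the orbits of the stabilizer of $F$.

We fix a frame $F^1=\{r_1,\dots,r_4\}$ with axis $e$. There are two more frames $F^2,F^3$ with axis $e$. They consist of the roots $\sum y_ir_i$, $y\in\{\pm1\}^4$, with $\prod y_i=1$ and $\prod y_i=-1$ respectively. Put
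\[
A:=\Omega\cap e^\perp,\qquad A_i:=A\cap r_i^\perp,\qquad B^m:=B_{F^m},\qquad B:=B^1.
\]
Then $A_{F^m}=A$, and $C_{F^m}$ is the union of the two sets $B^{m'}$ with $m'\neq m$.

We say that $F^m$ is the frame of \emph{type I} and \emph{class $m$}. Let $\rho_1,\dots,\rho_4$ be vectors representing the roots of $F^m$, in any order and with any signs. They define the following frames of \emph{class $m$}, listed with their monomials.
\[
\begin{array}{lll}
\text{Type II}&\rho_1&x_{\rho_3-\rho_4+\rho_1}\,x_{\rho_3-\rho_4-\rho_1}\\
&\rho_2&x_{\rho_3-\rho_4+\rho_2}\,x_{\rho_3-\rho_4-\rho_2}\\
&e+\rho_3+\rho_4&x_{e-\rho_3}\,x_{e-\rho_4}\\
&e-\rho_3-\rho_4&x_{e+\rho_3}\,x_{e+\rho_4}\\[5pt]
\text{Type III}&e+\rho_i+\rho_j&x_{\rho_i+\rho_j-\rho_k}\,x_{e+\rho_k}\qquad(\{i,j,k\}=\{1,2,3\})\\
&\rho_4&x_{e-\rho_1-\rho_2-\rho_3+\rho_4}\,x_{e-\rho_1-\rho_2-\rho_3-\rho_4}
\end{array}
\]
Each class contains $1+12+32$ frames, so this accounts for all of them. The four points of $A$ which occur in a frame of type II form the set $A\cap(\rho_3+\rho_4)^\perp$, which we call a \emph{conic}. There are $12$ conics. Each occurs once in each class, and the three classes give its three splittings into two pairs.

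\subsection{The action of the theta group}\label{subsec:action}
We need the following example from \cite[Subsections~4.3, 4.4]{OG3}. Let $X_0$ be the manifold of type OG6 associated to the Mukai vector $(0,2\Theta,-2)$ on a Jacobian surface $(J,\Theta)$ of Picard number $1$. There is a Lagrangian fibration $\pi\colon X_0\to|2\Theta|$. The group $T=J[2]\times\wh J[2]$ acts on $|2\Theta|$ through the usual action of $J[2]$. Let $\Lambda:=\pi^*\cO(1)$. By \cite[Proposition~4.5]{OG3} and its proof, there is a prime divisor $E\subset X_0$ of divisibility $2$ with
\[
q(E)=-4,\qquad q(\Lambda,E)=2,\qquad h^0(\cO(E))=1.
\]
The line bundle $L_0:=\Lambda^2(E)$ has square $4$ and divisibility $2$, and $q(L_0,D)\geq0$ for every prime divisor $D$. Hence it becomes big and nef on a birational HK model \cite[Proposition~17]{HT1}, and $h^0(L_0)=\chi(L_0)=40$. A very general small deformation of $(X_0,L_0)$ belongs to $\cM$. Since $h^0$ is constant, all sections of $L_0$ extend to these deformations.

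The divisor $E$ is $T$-invariant, so $\se^{L_0}=(\se^\Lambda)^2$ is trivial. Therefore $\se^L$ is trivial for all $(X,L)\in\cM$, and we may choose a lift to $L$ of the action of $T$. If $t\neq0$ and $\kappa(t)=0$, then $t$ acts on $L$ by the same sign $\sgn(t)$ over all of its $16$ fixed surfaces.

\begin{prp}\label{prp:forty}
Let $(X,L)\in\cM$. Then $H^0(X,L)$ is the sum of $40$ eigenlines with distinct characters. These may be indexed as $\chi_a\in T$, $a\in\Omega$, in such a way that for $a\ne b$ one has $\kappa(\chi_a+\chi_b)=1$ if and only if $a\perp b$. For every such indexing, and generators $x_a$ of the eigenlines, the following hold.
\begin{enumerate}
\item The four monomials of a frame $F$ have the same character $t_F$, and $F\mapsto t_F$ is a bijection onto the set of non zero zeroes of $\kappa$. Each $s\in T$ with $\kappa(s)=1$ is the character of exactly two monomials $x_ax_b$.
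\item The involution $t_F$ acts as $\sgn(t_F)$ on $x_a$ for $a\in A_F\cup B_F$, and as $-\sgn(t_F)$ for $a\in C_F$. In particular the latter sections vanish on $\Fix(t_F)$.
\end{enumerate}
\end{prp}

\begin{proof}
Let $\tr$ be the character of $H^0(X,L)$. By Kodaira vanishing, Proposition~\ref{prp:fixed} and \eqref{lefschetz},
\begin{equation}\label{traces}
\tr(0)=40,\qquad\tr(t)=\begin{cases}8\sgn(t)&\text{if $t\ne0$ and $\kappa(t)=0$,}\\0&\text{if $\kappa(t)=1$.}\end{cases}
\end{equation}
Thus $\tr^2=1536\cdot\one_{\{0\}}+32+32(-1)^\kappa$, whose transform is $6+32\cdot\one_{\{0\}}+2(-1)^\kappa$. The value at $0$, namely $40$, is the sum of the squares of the multiplicities. Hence the characters form a set $\Xi\subset T$ of $40$ elements. The other values show that $s\neq0$ is the sum of four unordered pairs in $\Xi$ if $\kappa(s)=0$, and of two if $\kappa(s)=1$. In particular the differences of elements of $\Xi$ span $T$.

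For $d\in T$ let $N(d):=\{c\in\Xi\mid\kappa(c+d)=1\}$. Since $\tr$ is supported on the zeroes of $\kappa$,
\[
\sum_{c\in\Xi}(-1)^{\kappa(c+d)}=\frac1{16}\sum_t(-1)^{\kappa(t)+\la d,t\ra}\tr(t)=16\cdot\one_\Xi(d).
\]
Hence $|N(d)|=12$ if $d\in\Xi$, and $|N(d)|=20$ otherwise. Call $a,b\in\Xi$ adjacent if $b\in N(a)$. For distinct $a,b\in\Xi$ we have
\[
4|N(a)\cap N(b)|-8=\sum_{c\in\Xi}(-1)^{\kappa(a+c)+\kappa(b+c)}=\pm\tr(a+b).
\]
So adjacent points have $2$ common neighbors, and non adjacent points have $0$ or $4$. There are $12\cdot9$ paths of length two from $a$ to its $27$ non neighbors, and therefore the latter number is always $4$.

Let $a,b,c\in\Xi$ be distinct, with $\tau$ common neighbors, and let $d=a+b+c$. For all $z$, the sum of the values of $\kappa$ at $a+z$, $b+z$, $c+z$, $d+z$ equals $\kappa(a+b)+\kappa(a+c)+\kappa(b+c)$. If $a,b,c$ are pairwise adjacent, it follows that $N(d)$ is the complement of the symmetric difference $N(a)\triangle N(b)\triangle N(c)$. Thus $|N(d)|=16-4\tau$, and $\tau=1$. So every edge lies in a unique clique of size $4$, and the numbers above show that these cliques are the lines of a generalized quadrangle of order $3$. If $a,b,c$ are pairwise non adjacent, $N(d)$ is the symmetric difference itself. Thus $|N(d)|=12+4\tau$, and $\tau\in\{0,2\}$.

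By \cite[6.2.1]{PT} the only generalized quadrangles of order $3$ are $Q(4,3)$ and the symplectic one. In the latter, three pairwise non adjacent points have $1$ or $4$ common neighbors. Hence our quadrangle is $Q(4,3)$, and we may identify $\Xi$ with $\Omega$.

The indicator function of $N(a)\triangle N(b)$ is $c\mapsto\la\chi_a+\chi_b,\chi_c\ra$ plus a constant. Hence this set determines $\chi_a+\chi_b$, and it indexes one of the two eigenspaces of that element. For $r\in F$ one checks in the basis $e,r_1,\dots,r_4$ that $N(e+r)\triangle N(e-r)=C_F$. Together with the count of pairs above this gives (1). Item (2) follows from \eqref{traces}.
\end{proof}

The sign changes by which $T$ acts belong to the binary code of the graph $\Omega$, a known code, see \cite{HPR}.

\subsection{Monodromy}
An indexing as in Proposition~\ref{prp:forty} is a \emph{labelling} of $(X,L)$. The group $W$ acts simply transitively on the labellings.

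\begin{prp}\label{prp:monodromy}
The monodromy of polarized families permutes the labellings of $(X,L)$ transitively.
\end{prp}

\begin{proof}
The spectral sequence of equivariant cohomology gives a homomorphism
\[
H^2(X;\ZZ)\to H^3(T;\ZZ)\cong\Hom(\textstyle\bigwedge^2T,\{\pm1\}).
\]
It maps $c_1(M)$ to $\se^M$ and it commutes with parallel transport. Every class is of type $(1,1)$ on some deformation, so by (c) the kernel is contained in the sublattice $D$ of classes of even divisibility. A loop which preserves each eigenline acts trivially on $T$, and hence on $H^2(X;\ZZ)/D\cong\FF_2^6$. It therefore suffices to show that the polarized monodromy group has at least $51840$ elements in its action on $\FF_2^6$.

By \eqref{acca}, $h^\perp$ contains $U^2\oplus A_2(-1)$, whose reduction modulo $2$ maps isomorphically to $H^2(X;\ZZ)/D$. On this reduction $q/2$ is a non degenerate quadratic form of minus type. Each vector on which it is non zero lifts to a vector of square $-2$: if the component in $U^2$ is non zero, adjust one coordinate by an even integer, and otherwise take a root of $A_2(-1)$. The corresponding reflections are polarized monodromy operators, and they generate $\Ort^-_6(\FF_2)$, of order $51840$.
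\end{proof}

Labelled pairs are thus parametrized by an irreducible variety. Consequently, for very general $(X,L)$, a constructible property which holds for one labelling holds for all of them. We refer to this by the words \emph{by symmetry}.

\subsection{The quadratic relations}

\begin{prp}\label{prp:relations}
Let $(X,L)\in\cM$ be very general.
\begin{enumerate}
\item For each frame $F$, with axis $e$, the four monomials of $F$ satisfy a linear relation
\begin{equation}\label{relations}
\sum_{r\in F}c(F,r)\,x_{e+r}\,x_{e-r}=0.
\end{equation}
It is unique up to a scalar, and all of its coefficients are non zero.
\item $L$ is base point free.
\end{enumerate}
\end{prp}

\begin{proof}
By \eqref{lefschetz}, the character of $H^0(X,L^2)$ is $640\cdot\one_{\{0\}}+12+8(-1)^\kappa$. Hence the eigenspace of $s\ne0$ has dimension $3$ if $\kappa(s)=0$, and dimension $2$ if $\kappa(s)=1$. In particular a relation \eqref{relations} exists.

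For uniqueness we specialize to $(X_0,L_0)$. Let $\sigma$ be an equation of $E$. The space of quadrics on $|2\Theta|$ has a basis of eigenvectors $Q_1,\dots,Q_{10}$, the classical fundamental quadrics. They are irreducible, and each non trivial character of $J[2]$ is the character of exactly three products $Q_iQ_j$. The sections $\sigma\cdot\pi^*Q_i$ are ten of the $x_a$. They vanish to order one along $E$, because $E$ dominates $|2\Theta|$. The other $x_a$ do not vanish along $E$, because $h^0(\Lambda^2)=10$. By Proposition~\ref{prp:forty}(1), three products with the same character give three monomials of a frame. They are pairwise non proportional and vanish to order two along $E$, while the fourth monomial vanishes to order at most one. So the monomials of this frame span a space of dimension $3$. The same holds on $X$, and by symmetry it holds for every frame. Some $c(F,r)$ is non zero, and by symmetry all of them are. This proves (1).

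Since $\Pic(X)=\ZZ L$, the divisors of the $x_a$ are prime, and distinct monomials $x_ax_b$ are not proportional. With (1) and Proposition~\ref{prp:forty}(1), this shows that every eigenspace of $H^0(X,L^2)$ with non trivial character is spanned by monomials. To prove (2) it suffices to show that these eigenspaces have no common zero. This is an open condition, so we may check it at one point of $\cM$.

Let $f:=2u_1+u_2$, and take $X_1$ with N\'eron--Severi group $\ZZ h\oplus\ZZ f$ and with $h$ in the positive cone. We have $q(xh+yf)=4x(x+2y)$. There are no classes of square $-2$, and those of square $-4$, namely $\pm(h-f)$, have divisibility $1$. By (d), $h$ is ample, and the primitive isotropic classes $f$ and $f':=2h-f$ are base point free. Suppose that $p$ is a common zero as above. Then evaluation at $p$ is a non zero $T$-invariant functional on $H^0(f)\otimes H^0(f')$. It is a decomposable tensor, so the theta group of $f$ preserves a line in $H^0(f)^\vee$. This forces $\se^f$ to be trivial, against (c).
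\end{proof}

\section{The projective model along a fixed $K3$ surface}\label{sec:K3}

\subsection{Main result}
In this section $(X,L)\in\cM$ is very general and labelled. Let $\varphi\colon X\to\PP^{39}$ be the finite morphism defined by the $x_a$, let $Y$ be its image, and let $Z\supset Y$ be the scheme defined by the relations \eqref{relations}.

\begin{thm}\label{thm:model}
The variety $Y$ is an irreducible component of $Z$, smooth in codimension $1$ and of degree $3840$, and $\varphi$ is its normalization. For each axis $e$, exactly $128$ points of $Z$ have $\Omega\cap e^\perp$ as set of indices of non zero coordinates. They lie on $Y$ and they are smooth points of $Z$.
\end{thm}

We use the notation of Subsection~\ref{subsec:frames}, and we speak of the type and class of a relation. Let $t_m:=t_{F^m}$ and $t:=t_1$. By Proposition~\ref{prp:forty}(2) we have $t_1+t_2+t_3=0$. Let $S$ be a component of $\Fix(t)$, and let $H<T$ be its stabilizer, of order $16$. The symbol $*$ stands for an unspecified non zero constant.

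\subsection{Restriction to the surface}

\begin{lmm}\label{lmm:veryample}
$L_{|S}$ is very ample of degree $8$.
\end{lmm}

\begin{proof}
By Proposition~\ref{prp:fixed} and its proof, the degree is $8$, the group $H/\la t\ra\cong(\ZZ/2)^3$ acts faithfully and symplectically on $S$, and $H^2(S;\QQ)^H=H^2(X;\QQ)$. So every invariant divisor class is proportional to $L_{|S}$. By \cite{SD}, if $L_{|S}$ is not very ample then either $S$ has an elliptic pencil of degree at most $2$, or $S$ is a double plane and $L_{|S}$ is the pull-back of $\cO(2)$. In the first case the pencil is unique by the Hodge index theorem, since distinct elliptic pencils have intersection number at least $2$. Its class is then invariant, which is absurd. In the second case $(\ZZ/2)^3$ would act faithfully on $\PP^2$, which is impossible.
\end{proof}

\begin{lmm}\label{lmm:eigen}
We have $H=H^\perp$ and $t_2,t_3\in H$, and $H$ is spanned by the differences of the $\chi_b$, $b\in B$. The decomposition of $H^0(S,L)$ into $H$-eigenspaces is of the form
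\[
\la\ell_1,\ell_2\ra\oplus\la\xi_1\ra\oplus\dots\oplus\la\xi_4\ra,
\]
where $x_{b|S}\in\la\ell_1,\ell_2\ra$ for $b\in B$ and $x_{a|S}\in\la\xi_i\ra$ for $a\in A_i$.
\end{lmm}

\begin{proof}
An element $s\in H\setminus\la t\ra$ has $8$ fixed points on $S$. They are not isolated in $\Fix(s)$, for otherwise $s+t$ would have a fixed component of dimension $4$. Hence $\kappa$ vanishes on $H$, and $H=H^\perp$. The trace of $s$ on $H^0(S,L)$ is $2\sgn(s)$. The squares of the multiplicities in this $6$-dimensional representation therefore add up to $8$, so the multiplicities are $2,1,1,1,1$. At a common fixed point we see that $\sgn(s+t)=\sgn(s)\sgn(t)$. By \eqref{traces}, the trace of $s$ on the span of the $x_a$ with $a\in A\cup B$ is then $8\sgn(s)$. Thus this span is isomorphic to $H^0(S,L)^{\oplus4}$.

It follows that congruence of characters modulo $H$ partitions $A\cup B$ into classes of sizes $8,4,4,4,4$. By symmetry the class of size $8$ is invariant under the stabilizer of $F^1$, so it is $B$. The points $e+r_1$, $e+r_2$, $e+r_3$ have the common neighbor $e+\sum r_i$. By the proof of Proposition~\ref{prp:forty}, the sum of their characters does not belong to $\Xi$. So the eight $\chi_b$ do not form an affine subspace, and their differences span $H$. The involutions $t_2,t_3$ act on all the $x_b$ by the same sign, and hence belong to $H^\perp=H$. Lastly, the monomials of the frames of type II and class $1$ show that the characters indexed by $A_i$ are congruent modulo $H$. So the classes of size $4$ are the $A_i$.
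\end{proof}

Let $P\in S$ be one of the $8$ fixed points of $t_2$. It lies on a component $S^m$ of $\Fix(t_m)$ for each $m$, where $S^1=S$, and the tangent space of $X$ at $P$ is the direct sum of the tangent planes of the $S^m$. Whatever we prove for $S$ holds also for $S^2$ and $S^3$.

\begin{lmm}\label{lmm:atP}
Keep notation as above.
\begin{enumerate}
\item $x_a(P)\neq0$ if and only if $a\in A$.
\item $\varphi$ embeds $S$ in a $\PP^5$, where it is the scheme defined by three of the relations of type II and class $1$. These have the form
\begin{equation}\label{threequadrics}
\xi_j^2=*\,\xi_1^2+q_j(\ell_1,\ell_2),\qquad j=2,3,4.
\end{equation}
Any two of the $\xi_i$ have finitely many common zeroes.
\item If $i\ne j$, then for any signs $x_{e\pm r_i}$ and $x_{e\pm r_j}$ restrict to a basis of $\la\ell_1,\ell_2\ra$, and they give local coordinates on $S$ at $P$.
\end{enumerate}
\end{lmm}

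\begin{proof}
By Proposition~\ref{prp:forty}(2), $x_a(P)=0$ for $a\notin A$. Since $L$ is base point free, $x_a(P)\ne0$ for some $a\in A$. By symmetry no $x_a$ with $a\in A$ vanishes identically on $S^1$ or on $S^2$. By Lemma~\ref{lmm:eigen}, the set of $a$ with $x_a(P)\neq0$ is then a union of sets $A\cap\rho^\perp$ with $\rho\in F^1$, and also a union of such sets with $\rho\in F^2$. Every set of the first kind meets every set of the second kind, and (1) follows.

The relations of type II and class $1$ restrict to equations as in \eqref{threequadrics}, where $q_j$ is a quadratic expression in the $x_{b|S}$, $b\in B$. If these were all multiples of one section $\ell$, a common zero of $\ell$ and $\xi_1$ would be a base point of $L$. Hence they span $\la\ell_1,\ell_2\ra$, and $\varphi$ embeds $S$ by Lemma~\ref{lmm:veryample}. The equations \eqref{threequadrics} define a complete intersection surface of degree $8$ containing $S$, hence equal to $S$. We have $q_j\ne0$, because $S$ is irreducible and spans $\PP^5$. So $\xi_1$ and $\xi_j$ have finitely many common zeroes, and the same argument applies to any pair. This proves (2).

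By \eqref{threequadrics}, $\ell_1,\ell_2$ give local coordinates at $P$. By symmetry all the $x_{b|S}$ are non zero, and if one of the pairs in (3) were dependent, all of these pairs would be. Then the $x_{b|S}$ would span a line. This proves (3).
\end{proof}

\subsection{The normal directions}

\begin{prp}\label{prp:local}
Let $Q\in S$ be a point at which at most one of the $\xi_i$ vanishes. Then $\varphi$ is an immersion at $Q$, and $Z$ is smooth of dimension $6$ at $\varphi(Q)$.
\end{prp}

\begin{proof}
Assume that $\xi_1\xi_2\xi_3(Q)\neq0$. We bound the two eigenspaces of $t$ in the Zariski tangent space of $Z$ at $\varphi(Q)$.

The invariant part is the tangent space of $Z^+:=Z\cap\{x_c=0,\ c\in C_{F^1}\}$. Let $\{a,a'\}\subset A_i$ and $\{d,d'\}\subset A_j$ be the class $1$ splitting of a conic. Here $a,a'$ differ by the sign of $r_j$. On $Z^+$ the relations of type II and classes $2,3$ read
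\[
x_ax_d=*\,x_{a'}x_{d'},\qquad x_ax_{d'}=*\,x_{a'}x_d.
\]
For $i,j\le3$ they show that $(x_a/x_{a'})^2$ is constant, and hence so is $x_a/x_{a'}$ near $\varphi(Q)$. Thus, locally on the scheme $Z^+$, the coordinates indexed by $A_i$ are constant multiples of each other for $i\le3$. The same equations then give this for $i=4$. Now take the relations of type III and class $1$ with $\rho_4=r_l$, $l\leq3$. After division by a unit, they become three-term linear relations among the $x_b$ with non zero constant coefficients. They express all the $x_b$ in terms of $x_{e+r_1}$ and $x_{e+r_4}$. So $Z^+$ is locally contained in the span of $\varphi(S)$, and by Lemma~\ref{lmm:atP}(2) it is locally equal to $\varphi(S)$. The invariant part has dimension $2$.

For $y\in\{\pm1\}^4$ write $x_y$ for the coordinate with index $e+\sum y_ir_i$. Let $y^{(i)}$ and $y^{(ij)}$ be obtained from $y$ by changing the indicated signs. The four roots given by $y^{(1)},\dots,y^{(4)}$ form one of the frames $F^2,F^3$. Take them as the $\rho$'s in a frame of type III, with $\rho_4$ given by $y^{(l)}$. The monomials are $x_{a_k}x_{y^{(k)}}$ for $k\ne l$, where $a_k\in A_k$, and $x_bx_y$, where $b=e-y_lr_l$. Along $S$ the linearized relation is therefore
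\begin{equation}\label{normal}
\sum_{k\ne l}*\,\xi_k\,dx_{y^{(k)}}+*\,x_b\,dx_y=0.
\end{equation}
For $l=2$ and $l=1$, this expresses $dx_{y^{(1)}}$ and $dx_{y^{(2)}}$ at $Q$ in terms of $dx_y$, $dx_{y^{(3)}}$, $dx_{y^{(4)}}$. So all sixteen differentials are determined by the four with $y_1=y_2=1$, and the anti-invariant part has dimension at most $4$. Since $\dim Y=6$, the scheme $Z$ is smooth of dimension $6$ at $\varphi(Q)$.

Now view the $dx_y$ as sections of $\cN^\vee\otimes L$ on $S$. Fix $y$, and let
\[
\omega_{ij}:=dx_y\wedge dx_{y^{(i)}}\wedge dx_{y^{(j)}}\wedge dx_{y^{(ij)}}\in H^0(S,\det\cN^\vee\otimes L^4)=H^0(S,L^4).
\]
Apply \eqref{normal} with $l=4$ to $y$ and to $y^{(1)}$. We get $\xi_3^2\omega_{13}=*\,\xi_2^2\omega_{12}$. By Lemma~\ref{lmm:atP}(2), $\omega_{12}$ is divisible by $\xi_3^2$, and in the same way by $\xi_4^2$. Hence it is a constant multiple of $\xi_3^2\xi_4^2$. The roots given by $y,y^{(12)}$ are two distinct elements of one of the frames $F^2,F^3$, and those given by $y^{(1)},y^{(2)}$ are two distinct elements of the other. The coordinates indexed by $B^2$ vanish on $S^3$, and conversely. So Lemma~\ref{lmm:atP}(3) for $S^2$ and $S^3$ gives $\omega_{12}(P)\neq0$. Thus $\omega_{12}=*\,\xi_3^2\xi_4^2$, and likewise $\omega_{34}=*\,\xi_1^2\xi_2^2$. The latter does not vanish at $Q$. Since $\varphi_{|S}$ is an embedding, $\varphi$ is an immersion at $Q$.
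\end{proof}

\subsection{Proof of Theorem~\ref{thm:model}}
By Proposition~\ref{prp:local}, $Y$ is a component of $Z$. Let $\Delta\subset X$ be the closed set of points at which $\varphi$ is not an immersion, or which map to a singular point of $Y$. It meets $S$ in a finite set. Every non zero effective divisor on $X$ is ample, so it meets $S$ in a set of positive dimension. Hence $\Delta$ has codimension at least $2$, and $Y$ is smooth in codimension $1$.

Over $Y\setminus\varphi(\Delta)$ the map $\varphi$ is a finite \'etale cover. Its source is simply connected, being the complement in $X$ of a subset of codimension at least $2$. So the cover is Galois. The covering transformations extend to $X$, which is the normalization of $Y$ in $\CC(X)$. An automorphism of the very general $X$ acts as $\pm1$ on $L^\perp\subset H^2(X)$, and $T$ acts faithfully on $Y$ by \eqref{traces}. Therefore, if $\varphi$ is not birational, the Galois group is generated by an antisymplectic involution $\iota$. It commutes with $T$, because $\varphi$ is equivariant. Thus $\iota(S)$ is a component of $\Fix(t)$, and $\iota(S)=s(S)$ for some $s\in T$. Then $s$ preserves $\varphi(S)$, and hence the three-term linear relations among the $x_{b|S}$. By Lemma~\ref{lmm:atP}(3) it acts on all the $x_b$ by the same sign, and so $s\in H$ by Lemma~\ref{lmm:eigen}. It follows that $\iota(S)=S$. As $\varphi_{|S}$ is injective, $\iota$ fixes the symplectic surface $S$ pointwise, a contradiction. So $\varphi$ is the normalization of $Y$, and $\deg Y=60\cdot4^3=3840$.

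The $16\cdot8=128$ common fixed points of $t_1,t_2$ map to smooth points of $Z$ whose non zero coordinates are indexed by $A$. The images are distinct, because $\varphi$ is an isomorphism over the smooth locus of $Y$. It remains to show that $Z$ has no more such points. Any one of them is obtained from $\varphi(P)$ by multiplying the coordinates by constants $\lambda_a$, $a\in A$. The relations of type II give $\lambda_a\lambda_{a'}=\lambda_d\lambda_{d'}$ for every splitting of every conic. Hence $\lambda_a^2$ is constant, and we may assume that $\lambda$ is a sign function with product $1$ on each conic. Since $A_i\cup A_j$ is the union of two disjoint conics, the product of $\lambda$ over $A_i$ does not depend on $i$. Suppose that it is $1$. Then $\lambda(\sum y_jr_j)=\pm\prod_{j\in N_i}y_j$ on $A_i$, where $N_i\not\ni i$ is a set of even cardinality. The conditions on the conics say that $j\in N_i$ if and only if $i\in N_j$. There are $8$ graphs on four vertices with all degrees even. So there are at most $2\cdot8\cdot2^4$ sign functions, and at most $128$ points. \qed

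\section{The coefficients}\label{sec:coeff}

\subsection{Main result}
We keep the assumptions and notation of Section~\ref{sec:K3}.

\begin{thm}\label{thm:coeff}
The sections $x_a$ and the relations \eqref{relations} may be rescaled so that $c(F,r)=\beta_r$ depends only on $r$. For every such choice $\beta\in\cB$.
\end{thm}

A \emph{system} is a function $c(F,r)\in\CC^*$ on the $540$ pairs with $r\in F$. Systems form a torus on which $W$ acts. To \emph{rescale} a system is to multiply it by $\mu_F\lambda_{e+r}\lambda_{e-r}$, where $e$ is the axis of $F$ and $\mu_F,\lambda_a\in\CC^*$. A system is \emph{standard} if after rescaling it depends only on $r$. Standard systems form a subtorus.

\subsection{Frames through a root}

\begin{dfn}
A system $c$ is \emph{flat} if for each root $r$ there is a function $f_r$, from the roots orthogonal to $r$ to $\CC^*$, such that $c(F,\cdot)$ is proportional to $f_r$ on $F\setminus\{r\}$ for every frame $F\ni r$.
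\end{dfn}

\begin{lmm}\label{lmm:flat}
The system of coefficients in \eqref{relations} is flat, for every choice of the generators $x_a$.
\end{lmm}

\begin{proof}
The roots orthogonal to $r$ form a root system $A_5$. We may identify them with the $15$ pairs in a set of six elements, and the frames through $r$ with the $15$ partitions into three pairs. The incidence graph is that of a generalized quadrangle. Its first homology is generated by its $8$-cycles, and these are permuted transitively by the symmetric group on six elements. Flatness at $r$ means that the alternating product of the $c(F,s)$ along each cycle is $1$. Since $F^1$ was an arbitrary ordered frame, it suffices to treat one $8$-cycle for $r=r_4$.

For signs $\epsilon,\eta$ let $F_{\epsilon\eta}$ be the frame of type III given by $(\rho_1,\dots,\rho_4)=(\epsilon r_1,\eta r_2,r_3,r_4)$. These four frames and the four roots $e+\epsilon r_1+r_3$, $e+\eta r_2+r_3$ form an $8$-cycle. On $S$ write $x_{\epsilon r_1+\eta r_2+r_3}=k_{\epsilon,\eta}\,\xi_4$. Let $\bar x_b$ be the class of $x_{b|S}$ in the line $\la\ell_1,\ell_2\ra/\la x_{e+r_3}\ra$. By Lemma~\ref{lmm:atP} the relation of $F_{\epsilon\eta}$ gives
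\[
\frac{c(F_{\epsilon\eta},e+\eta r_2+r_3)}{c(F_{\epsilon\eta},e+\epsilon r_1+r_3)}
=-\frac{k_{\epsilon,-\eta}}{k_{-\epsilon,\eta}}\cdot\frac{\bar x_{e+\eta r_2}}{\bar x_{e+\epsilon r_1}}.
\]
Raise this to the power $\epsilon\eta$ and multiply over the four choices of signs. The right hand side gives $1$.
\end{proof}

Flat systems form a $W$-invariant subgroup. By the lemma it contains all rescaling factors, so flatness is preserved by rescaling.

\subsection{The normal form}
The $24$ vectors of $e^\perp$ which represent roots are the reductions modulo $3$ of the root system
\[
D_4=\{\pm r_i,\ \tfrac12(\pm r_1\pm r_2\pm r_3\pm r_4)\}\subset\RR^4.
\]
Let $\Pi\subset\RR^4$ be the set of sums of two orthogonal elements of $D_4$. It is the set of vertices of a $24$-cell. For each $m$, every $n\in\Pi$ is in exactly one way the sum of two vectors representing roots of $F^m$. The roots outside $e^\perp$ are the $e+n$ with $n\in\Pi$. The frames of type III correspond to the $96$ triangular faces of the $24$-cell, and each edge $\{n,n'\}$ lies in exactly one such frame of each class.

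\begin{dfn}
A system $c$ is \emph{normalized} if the following hold.
\begin{enumerate}
\item $c(F,\rho)=1$ whenever $F$ has type I or II and $\rho\perp e$.
\item There are functions $\beta^m\colon\Pi\to\CC^*$ such that $c(F,e+n)=\beta^m(n)$ whenever $F$ has class $m$.
\end{enumerate}
For $F$ of type III we then let $\gamma(F)$ be the coefficient of the root $\rho_4$.
\end{dfn}

\begin{lmm}\label{lmm:normalized}
The system in \eqref{relations} can be rescaled to a normalized one.
\end{lmm}

\begin{proof}
Choose an isotropic line contained in $A$. It meets each conic in exactly one point. Scale the $x_a$, $a\in A$, so that $\varphi(P)$ has coordinates $-1$ on this line and $1$ on the rest of $A$. In each relation of type II the first two monomials then take opposite values at $P$. Their coefficients are therefore equal, and we make them $1$. By scaling the coordinates indexed by $B^m$ we make the coefficients of $F^m$ equal to $1$. The relations of type II now define the $\beta^m$. Let $\rho\in F^m$. Because of $F^m$, we may assume that $f_\rho=1$ on $F^m\setminus\{\rho\}$. The frames of type II through $\rho$ then give $f_\rho(e+n)=\beta^m(n)$. By flatness the relations of type III can be scaled as required.
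\end{proof}

Let $\zeta\in\CC^*$ and let $\psi$ be a character of the lattice spanned by $D_4$. Rescale by $\lambda_{e+\rho}=\zeta\psi(\rho)$ for $e+\rho\in B^m$. After adjusting the factors $\mu_F$, a normalized system stays normalized. The function $\beta^m(n)$ is multiplied by $\zeta^2\psi(-n)$, and the other two functions do not change. So we may multiply each $\beta^m$ by any constant and by any character.

\begin{lmm}\label{lmm:signs}
Let $c$ be flat and normalized.
\begin{enumerate}
\item After a rescaling as above, the following holds for $\{m,m'\}=\{2,3\}$. If $\rho_1,\dots,\rho_4$ represent $F^{m'}$, then $(\beta^m/\beta^1)(\pm\rho_i\pm\rho_j)$ is a sign $\tau^m_{ij}$ which depends only on $\{i,j\}$.
\item If $\beta^1=\beta^2=\beta^3$, then $c$ is standard.
\end{enumerate}
\end{lmm}

\begin{proof}
Let $\{n,n'\}$ be an edge, and let $G_m$ be the frame of class $m$ through it. Let $\rho$ be its root in $e^\perp$, and put $f:=f_{e+n}$. The frame $G_m$ gives $f(e+n')/f(\rho)=\beta^m(n')/\gamma(G_m)$. The frame of type II through $\rho$ and $e\pm n$ gives $f(e-n)/f(\rho)=\beta^m(-n)$. Hence
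\begin{equation}\label{edge}
\frac{\beta^m(n')}{\beta^m(-n)\,\gamma(G_m)}\quad\text{does not depend on $m$.}
\end{equation}
Let $\delta:=\beta^2/\beta^1$. Applying \eqref{edge} to $(n,n')$ and to $(n',n)$ we get
\[
\gamma(G_2)/\gamma(G_1)=\delta(n')/\delta(-n)=\delta(n)/\delta(-n').
\]
So $\delta(n)\delta(-n)$ is constant. Multiplying $\beta^2$ by a constant, we may assume that
\begin{equation}\label{odd}
\delta(n)\delta(-n)=1,\qquad\gamma(G_2)/\gamma(G_1)=\delta(n)\delta(n').
\end{equation}
Let $\rho_1,\dots,\rho_4$ represent $F^3$. Put $n=\rho_1+\rho_2$, and let $n_1,\dots,n_4$ be $\rho_1+\rho_3$, $\rho_1+\rho_4$, $\rho_1-\rho_3$, $\rho_1-\rho_4$. The four triangles $\{n,n_i,n_{i+1}\}$, with $i\in\ZZ/4$, are not of class $3$, so they alternate between classes $1$ and $2$. The alternating product of \eqref{odd} over the edges $\{n,n_i\}$ gives $\delta(n_1)\delta(n_3)=\delta(n_2)\delta(n_4)$. Thus $\delta(\rho_i+\rho_j)\delta(\rho_i-\rho_j)$ does not depend on $j$. Choose a character $\psi$ such that this number equals $\psi(\rho_i)^2$ for each $i$, and divide $\beta^2$ by $\psi$. Then
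\[
\delta(\rho_i-\rho_j)=\delta(\rho_i+\rho_j)^{-1}=\delta(\rho_j-\rho_i).
\]
With \eqref{odd} this proves (1) for $m=2$. The case $m=3$ is the same.

If the $\beta^m$ coincide, \eqref{edge} shows that $\gamma$ takes the same value on triangles with a common edge, so it is constant. Rescaling by $\lambda_b=\zeta$ on $B^1\cup B^2\cup B^3$ and normalizing again multiplies every $\beta^m$ by $\zeta^2$, and $\gamma$ by $\zeta^3$. So we may assume that $\gamma=1$, and then $c(F,r)$ depends only on $r$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:coeff}}
Put the system $c$ of $X$ in the form of Lemma~\ref{lmm:signs}(1). By Lemma~\ref{lmm:signs}(2), $c^2$ is standard. So the class $[c]$ in the quotient torus of systems modulo standard systems is one of its finitely many $2$-torsion points. By symmetry $[c]$ is the same for all labellings, i.e.~it is $W$-invariant.

Let $g\in W$ fix $e$ and $r_4$, and permute $r_1,r_2,r_3$ cyclically. It acts on each $F^m$ as a $3$-cycle. The system $c':=c\cdot g(c)\cdot g^2(c)$ is flat and normalized, and its signs $\tau^m_{ij}$ are invariant under a $3$-cycle. Such signs have the form $\pm\sigma_i\sigma_j$, with a constant overall sign, where $\sigma_i=1$ on the three permuted indices. They are thus the values of a constant times a character, and a rescaling removes them. By Lemma~\ref{lmm:signs}(2), $c'$ is standard. Since $[c']=[c]^3=[c]$, so is $c$.

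Now suppose that $c(F,r)=\beta_r$. Since $F^1$ is arbitrary, it suffices to prove \eqref{cubics} for $a=e-\sum r_i$. For $\{i,j,k,l\}=\{1,2,3,4\}$ put
\[
\beta_{ij}:=\beta_{e+r_i+r_j},\qquad\beta_{ij|kl}:=\beta_{r_i+r_j-r_k-r_l},\qquad D_{ij|kl}:=\beta_{ij}\beta_{kl}\beta_{ij|kl}.
\]
The equation to be proved is $D_{12|34}+D_{13|24}+D_{14|23}=0$. Let $p_{lk}:=x_{r_i+r_j-r_k}(P)$. Let $M$ be the $4\times4$ matrix with zero diagonal and with $M_{lk}:=\beta_{ij}p_{lk}$. Differentiating at $P$ four of the relations of type III and class $1$ we get $\sum_kM_{lk}\,dx_{e+r_k}=0$ for each $l$. By Lemma~\ref{lmm:atP}(3), $M$ has rank at most $2$. The vanishing of the minor with rows $1,2,3$ and columns $2,3,4$ reads
\begin{equation}\label{minor}
\frac{M_{12}M_{34}}{M_{14}M_{32}}+\frac{M_{13}M_{24}}{M_{14}M_{23}}=1.
\end{equation}
One of the relations of type II with axis $r_1+r_3$, evaluated at $P$, is
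\[
\beta_{14|23}\,p_{12}p_{34}+\beta_{12|34}\,p_{14}p_{32}=0.
\]
So the first term of \eqref{minor} equals $-D_{12|34}/D_{14|23}$. Exchanging $2$ and $3$, the second equals $-D_{13|24}/D_{14|23}$. This is the required equation. \qed

\subsection{The parameter space}
For $a\in\Omega$ and $z\in\CC^*$, consider the transformation of $(\CC^*)^{36}$ which multiplies $\beta_r$ by $z^2$ for the nine roots $r\perp a$. Let $\Gamma$ be the torus generated by these transformations. Let $\mathscr U\subset(\CC^2)^8$ be the open set where all the coordinates of $\beta(v)$ are non zero.

\begin{lmm}\label{lmm:torus}
Keep notation as above.
\begin{enumerate}
\item $\Gamma$ preserves $\cB$, and it changes $Z_\beta$ by diagonal projectivities.
\item Every point of $\cB$ is in the $\Gamma$-orbit of $\beta(v)$ for some $v\in\mathscr U$.
\item The $\Gamma$-orbit of $\beta(v)$ depends only on the orbit of $v$ under $\SL_2\times(\CC^*)^8$.
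\end{enumerate}
\end{lmm}

\begin{proof}
Each of the three triples attached to $b\in\Omega$ contains the same number of roots orthogonal to $a$. This number is $3$ if $b=a$, it is $1$ if $b\not\perp a$, and it is $0$ otherwise. So $\cB$ is preserved. Along with the transformation of $\beta$, multiply $x_a$ by $z^3$, and $x_b$ by $z$ for $b\not\perp a$. Then the quadric of $F$ in \eqref{quadrics} is multiplied by $z^2$, $z^4$ or $z$ according as $a$ belongs to $A_F$, $B_F$ or $C_F$. This proves (1).

Let $\beta\in\cB$. If $\rho\in F^m$, the roots in $e^\perp$ orthogonal to $e+\rho$ are those of $F^m\setminus\{\rho\}$. Using these elements of $\Gamma$ we may assume that $\beta=1$ on $F^2\cup F^3$. Define skew symbols $[i^\epsilon j^\eta]$, for $i\neq j$, by setting $[i^\epsilon j^\eta]:=\beta_{e+\epsilon r_i+\eta r_j}$ for the ordered pairs listed in \eqref{param}. For $a=e-\sum\epsilon_ir_i$, equation \eqref{cubics} is the Pl\"ucker relation for the four indices $i^{\epsilon_i}$. Choose $v_1^+,v_2^+$ with determinant $[1^+2^+]$. Define $v_3^\pm,v_4^\pm$ by prescribing their determinants with $v_1^+,v_2^+$. Then define $v_1^-,v_2^-$ by prescribing their determinants with $v_3^+,v_4^+$. The Pl\"ucker relations show that $\det(v_i^\epsilon,v_j^\eta)=[i^\epsilon j^\eta]$, first for $ij=34$, then for $ij=12$, and then in the remaining cases. Lastly, equation \eqref{cubics} for $a=r_i+r_j+r_k$ is the formula for $\beta_{r_l}$ in \eqref{param}. This proves (2).

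The point $\beta(v)$ is $\SL_2$-invariant. Multiplying $v_i^\epsilon$ by $z^2$ has the effect of the transformation attached to $a=e+\epsilon r_i$. This proves (3).
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:eight}}
Let $\cB'\subset\cB$ be the set of points for which Items (1)--(3) of Theorem~\ref{thm:main} hold. It is constructible, and it is $\Gamma$-invariant by Lemma~\ref{lmm:torus}(1). By Theorems~\ref{thm:model} and~\ref{thm:coeff}, the very general point of $\cM$ is represented by $(X_\beta,L_\beta)$ for some $\beta\in\cB'$.

Let $\mathscr U':=\{v\in\mathscr U\mid\beta(v)\in\cB'\}$. After stratifying this constructible set, the normalizations $X_{\beta(v)}$ form smooth polarized families, and we get a classifying map $\mathscr U'\to\cM$. By Lemma~\ref{lmm:torus}(2) its image contains the very general point, and hence a dense open subset of $\cM$. By Lemma~\ref{lmm:torus}(3) its fibers are unions of orbits of $\SL_2\times(\CC^*)^8$. These orbits have dimension $11$, because $v_1^+,v_2^+,v_3^+$ are pairwise independent. Hence $\dim\mathscr U'\ge5+11=16$, and $\mathscr U'$ contains a dense open subset of $(\CC^2)^8$. Since $\dim M_{0,8}=5$, this proves Theorem~\ref{thm:eight}.

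It follows that $\beta(\mathscr U)\subset\cB$. By Lemma~\ref{lmm:torus}, $\cB$ is the image of $\Gamma\times\mathscr U$, so it is irreducible. The constructible subset $\cB'$ contains the image of $\Gamma\times\mathscr U'$, so it contains a dense open subset of $\cB$. This proves Theorem~\ref{thm:main}. \qed

\begin{thebibliography}{BBFW}

\bibitem[ABGR]{ABGR} D.~Agostini, P.~Beri, F.~Giovenzana, \'A.~D.~R\'ios Ortiz, \emph{Coble duality for Jacobian Kummer fourfolds}, arXiv:2505.14490.

\bibitem[BBFW]{BBFW} I.~Barros, P.~Beri, L.~Flapan, B.~Williams, \emph{Cones of Noether--Lefschetz divisors and moduli spaces of hyperk\"ahler manifolds}, arXiv:2407.07622.

\bibitem[BD]{BD} A.~Beauville, R.~Donagi, \emph{La vari\'et\'e des droites d'une hypersurface cubique de dimension $4$}, C. R. Acad. Sci. Paris \textbf{301} (1985).

\bibitem[DV]{DV} O.~Debarre, C.~Voisin, \emph{Hyper-K\"ahler fourfolds and Grassmann geometry}, J. Reine Angew. Math. \textbf{649} (2010).

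\bibitem[Flo]{Flo} S.~Floccari, \emph{Sixfolds of generalized Kummer type and K3 surfaces}, arXiv:2210.02948.

\bibitem[FF]{FF} S.~Floccari, L.~Fu, \emph{The Hodge conjecture for Weil fourfolds with discriminant 1 via singular OG6-varieties}, arXiv:2504.13607.

\bibitem[GRS]{GRS} F.~Giovenzana, A.~Rojas, J.~Song, \emph{A locally complete family of Kummer type hyperk\"ahler fourfolds}, arXiv:2611.16593.

\bibitem[GKLR]{GKLR} M.~Green, Y.-J.~Kim, R.~Laza, C.~Robles, \emph{The LLV decomposition of hyper-K\"ahler cohomology}, Math. Ann. \textbf{382} (2022).

\bibitem[HPR]{HPR} W.~Haemers, R.~Peeters, J.~van Rijckevorsel, \emph{Binary codes of strongly regular graphs}, Des. Codes Cryptogr. \textbf{17} (1999).

\bibitem[HT1]{HT1} B.~Hassett, Y.~Tschinkel, \emph{Moving and ample cones of holomorphic symplectic fourfolds}, Geom. Funct. Anal. \textbf{19} (2009).

\bibitem[HT2]{HT2} B.~Hassett, Y.~Tschinkel, \emph{Hodge theory and Lagrangian planes on generalized Kummer fourfolds}, Mosc. Math. J. \textbf{13} (2013).

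\bibitem[Mar]{Mar} E.~Markman, \emph{A survey of Torelli and monodromy results for holomorphic-symplectic varieties}, in Complex and differential geometry, Springer Proc. Math. \textbf{8} (2011).

\bibitem[Mat]{Mat} D.~Matsushita, \emph{On isotropic divisors on irreducible symplectic manifolds}, Adv. Stud. Pure Math. \textbf{74} (2017).

\bibitem[MR]{MR} G.~Mongardi, A.~Rapagnetta, \emph{Monodromy and birational geometry of O'Grady's sixfolds}, J. Math. Pures Appl. \textbf{146} (2021), arXiv:1909.07173.

\bibitem[MRS]{MRS} G.~Mongardi, A.~Rapagnetta, G.~Sacc\`a, \emph{The Hodge diamond of O'Grady's six-dimensional example}, Compos. Math. \textbf{154} (2018).

\bibitem[MW]{MW} G.~Mongardi, M.~Wandel, \emph{Automorphisms of O'Grady's manifolds acting trivially on cohomology}, Algebr. Geom. \textbf{4} (2017), arXiv:1411.0759.

\bibitem[OG1]{OG1} K.~G.~O'Grady, \emph{A new six-dimensional irreducible symplectic variety}, J. Algebraic Geom. \textbf{12} (2003).

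\bibitem[OG2]{OG2} K.~G.~O'Grady, \emph{Irreducible symplectic 4-folds and Eisenbud--Popescu--Walter sextics}, Duke Math. J. \textbf{134} (2006).

\bibitem[OG3]{OG3} K.~G.~O'Grady, \emph{Theta groups and projective models of hyperk\"ahler varieties}, arXiv:2204.09582.

\bibitem[PT]{PT} S.~E.~Payne, J.~A.~Thas, \emph{Finite generalized quadrangles}, second edition, European Mathematical Society, 2009.

\bibitem[Rap]{Rap} A.~Rapagnetta, \emph{Topological invariants of O'Grady's six dimensional irreducible symplectic variety}, Math. Z. \textbf{256} (2007).

\bibitem[Rio]{Rio} \'A.~D.~R\'ios Ortiz, \emph{Riemann--Roch polynomials of the known hyperk\"ahler manifolds}, arXiv:2006.09307.

\bibitem[SD]{SD} B.~Saint-Donat, \emph{Projective models of K3 surfaces}, Amer. J. Math. \textbf{96} (1974).

\end{thebibliography}
\end{document}
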